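# Algebraic integrability of first-order differential equations is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether a planar polynomial vector field with algebraic coefficients has a rational first integral. This solves the problem posed by Poincaré in 1891. The algorithm applies to every codimension one foliation on a projective variety. It rests on an alternative predicted by Painlevé: either the degree of the first integral is explicitly bounded, or the foliation has an algebraic integrating factor of explicitly bounded degree. We deduce that Liouvillian integrability in the plane is decidable, and we prove a conjecture of Cousin, Lins Neto and Pereira on invariant curves of small degree.

## 1. Introduction

Casale [Cas] and Malgrange [Ma] showed that the Galois groupoid of a codimension one foliation measures the transcendence of its first integrals. Transverse rank 0, 1, 2 and 3 correspond to first integrals of meromorphic, Darboux, Liouville and Riccati type. This does not tell us which case holds for a given equation. For algebraic foliations, the first case is Poincaré's problem [Po]:

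> Given polynomials $P,Q$, decide whether $P\,dx+Q\,dy=0$ has a nonconstant rational first integral.

### Previous results

First integrals of a prescribed degree can be computed [CC], so the difficulty is to know when to stop searching.

- Cerveau–Lins Neto [CL] and Carnicer [Car] bounded the degree of invariant curves that are nodal or contain no dicritical singularity.
- Lins Neto [LN] showed that the degree of a first integral cannot be bounded in terms of the degree of the foliation and the analytic types of its singularities. See also [GMMP].
- Galindo and Monserrat [GM1, GM2] solved the problem when a certain cone of curves is polyhedral, and when there is only one dicritical divisor.
- When the genus of the general leaf is given, Pereira [Pe], Pereira–Svaldi [PS] and Vassiliadis [Va] bounded the degree for non-isotrivial fibrations of genus at least two. The algorithm of [GMP] also takes the genus as input. Lü and Tan [LT] treated foliations of general type with small slope.
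- Cousin, Lins Neto and Pereira [CLP] decided Liouvillian integrability for plane foliations known in advance to have no rational first integral.

### New results

**Theorem A.** *There is an algorithm which, given a codimension one foliation on a smooth projective variety over $\overline{\mathbb Q}$, decides whether it has a nonconstant rational first integral, and computes one if it does.*

There is no hypothesis on the singularities or on the genus. Implicit equations $\Phi(x,y,y')=0$ are included: use the form $dy-p\,dx$ on a smooth model of the surface $\Phi(x,y,p)=0$.

Painlevé [Pa, pp. 216–217] predicted the shape of a solution. One should either recognize whether the integral is algebraic, or reduce the equation to a quadrature. In the latter case one must decide whether an abelian integral of the first or third kind has only two periods or one. Our main geometric result confirms this prediction.

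Let $\mathcal F$ be a foliation on a smooth complex projective surface $X$, with canonical bundle $K_{\mathcal F}=T_{\mathcal F}^*$ and normal bundle $N_{\mathcal F}$. A singular point is *elementary* if the linear part of a local generating vector field is not nilpotent. By Seidenberg's theorem, finitely many blow-ups make all singular points elementary [Br, Ch. 1]. A *saddle* is a singular point whose eigenvalues have quotient $-a/b\in\mathbb Q_{<0}$. Its *ratio* is $\max(a/b,b/a)$.

Fix a base-point-free divisor $H$ with $H^2>0$, and call $H\cdot C$ the degree of a curve $C$. Let $s$ be the number of saddles and $\Lambda\ge1$ the product of their ratios. Put
$$n=s+4,\qquad h=\max\{1,\ K_{\mathcal F}\cdot H+H^2,\ |N_{\mathcal F}\cdot H|\},\qquad N=10^4\,h\,n^5\Lambda^4 .$$
If $\mathcal F$ comes from a foliation of degree $d$ on $\mathbb P^2$ and $H$ from a line, then $K_{\mathcal F}\cdot H=d-1$ and $h=N_{\mathcal F}\cdot H=d+2$.

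A *flat quotient* is a pair $(B,\theta)$ obtained as follows. Take a group $G$ which is an elliptic curve or $\mathbb G_m$, an invariant 1-form $\xi\neq0$ on $G$, and a group $\mu_k$ of automorphisms of $G$ of order $k\in\{1,2,3,4,6\}$. Then $B$ is the smooth completion of $G/\mu_k$, and $\theta$ is the rational $k$-differential on $B$ that pulls back to $\xi^{\otimes k}$.

**Theorem B.** *Suppose that $\mathcal F$ has elementary singularities and a rational first integral. Let $f:X\dashrightarrow B$ be the map to a smooth projective curve, with irreducible general fibre, that defines $\mathcal F$. Let $D$ be the degree of its fibres. Then at least one of the following holds.*

1. *$D\le N$.*
2. *There is a flat quotient $(B,\theta)$ such that the zeros and poles of $f^*\theta$ lie on an invariant curve of degree at most $N$, and the poles have order at most $k$.*

In case 2, the foliation is defined by the closed algebraic form $(f^*\theta)^{1/k}$, whose degree is bounded however large $D$ is. This is what happens in Lins Neto's examples.

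The next theorem was conjectured in [CLP, §1.1], where it is proved for foliations of Kodaira dimension 0 or 1.

**Theorem C.** *A foliation of degree $d$ on $\mathbb P^2_{\mathbb C}$ with a rational first integral has an invariant algebraic curve of degree at most $C_d$, where $C_d=2^{O(d^2)}$ is explicit and depends only on $d$.*

**Corollary D.** *For a foliation on $\mathbb P^2$ over $\overline{\mathbb Q}$, one can decide whether it has a Liouvillian first integral. One can also decide whether it has an integrating factor $R^{1/k}$ for some rational function $R$ and some $k\geq1$.*

In the dictionary of [Cas, Ma], one can therefore decide whether the transverse rank of the Galois groupoid is $0$, $1$, $2$ or greater than $2$.

Pereira and Svaldi [PS] conjectured that the Zariski closure of the set of algebraically integrable plane foliations of degree $d$ consists of transversely projective foliations. They proved this in bounded genus. We obtain a stronger conclusion in arbitrary genus, under a local hypothesis.

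**Corollary E.** *Fix $d$ and $\lambda$. Consider the foliations of degree $d$ on $\mathbb P^2_{\mathbb C}$ that have a rational first integral and whose saddles, on the minimal model with elementary singularities, have ratio at most $\lambda$. Their Zariski closure consists of transversely affine foliations.*

We do not prove the full Pereira–Svaldi conjecture, and we do not distinguish transverse rank 3 from infinite rank. Nor do we bound the invariant curves of foliations without a rational first integral, a different question that also bears Poincaré's name.

### The method

The new ingredient is Proposition 3.1. It implies that a fibre of $f$ cannot split into two parts of large degree joined by few saddles of small multiplicity. So each fibre either has almost constant multiplicity or has only large multiplicities. This defines an orbifold structure on $B$, and for large $D$ the Riemann–Hurwitz formula forces it to be Euclidean.

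Proposition 3.1 was suggested by the inequalities of Moriwaki [Mo] and Zhang [Zh] for semistable fibrations. Its proof uses only the Hodge index theorem, in the way it is used to show that Néron–Tate heights over function fields are nonnegative.

## 2. The fibres of a first integral

In Sections 2–4 we keep the hypotheses of Theorem B. We use the local theory of elementary singularities from [Br, Ch. 1].

### 2.1 Singular points

Call a singular point a *node* if, in suitable coordinates, it has the first integral $y^p/x^q$ with $p,q$ coprime positive integers.

An elementary singular point that is not a node has at most two separatrices, and they are smooth and transverse. Infinitely many fibres pass through any indeterminacy point of $f$, so $f$ is holomorphic at such a singular point. In suitable coordinates it equals $x^ay^b$, and $a,b>0$ because the point is singular. Hence every singular point is either a node or a saddle at which $f=x^ay^b$.

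Let $\tilde X\to X$ be obtained by minimally resolving the indeterminacy of $y^p/x^q$ at each node. This resolution is toric. The exceptional curves over a node form a chain, and $y^p/x^q$ is nonconstant on exactly one of them. The others form at most two subchains, each attached to the strict transform of one coordinate axis. The map $\tilde f:\tilde X\to B$ is a morphism with connected fibres.

### 2.2 The graph of a fibre

For $b\in B$, write the image in $X$ of the divisor $\tilde f^*b$ as $\sum m_iC_i$. Put
$$d_i=H\cdot C_i\ge0,\qquad r_b=\sum_i d_i .$$
We call $m_id_i$ the *weight* of $C_i$. The weights add up to $D$.

Let $\Gamma_b$ be the graph with vertices $C_i$ and one edge for each saddle on this fibre. Loops are allowed. By §2.1, the dual graph of $\tilde f^*b$ is $\Gamma_b$ with some pendant chains attached, so $\Gamma_b$ is connected. The saddle corresponding to an edge $ij$ has ratio $\max(m_i/m_j,m_j/m_i)$. Consequently:

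- each fibre has at most $s+1$ components;
- at most $s$ fibres are reducible;
- $m_i\le\Lambda m_j$ for any two components of the same fibre.

### 2.3 Riemann–Hurwitz

If $\tau$ is a nonzero rational $k$-differential on $B$, then $f^*\tau$ is a rational section of $(N_{\mathcal F}^*)^{\otimes k}$. Its divisor is supported on fibres, and
$$\operatorname{ord}_{C_i}f^*\tau=m_i(\operatorname{ord}_b\tau+k)-k. \tag{1}$$
Take $k=1$ and intersect with $H$. Writing $\nu=N_{\mathcal F}\cdot H$ and $g_B$ for the genus of $B$, we obtain the classical formula
$$\sum_{b\in B}(D-r_b)=(2-2g_B)D-\nu. \tag{2}$$

Let $B_0\subset B$ be the set of points whose fibre in $X$ is reducible or non-reduced. The terms on the left of (2) are nonnegative, and an irreducible non-reduced fibre contributes at least $D/2$. Hence
$$|B_0|\le s+4=n\qquad\text{if } D>2h. \tag{3}$$

Now choose orders $e_b\in\mathbb Z_{>0}\cup\{\infty\}$, with $e_b=1$ outside $B_0$, and put
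$$\chi=2-2g_B-\sum_b\Big(1-\frac1{e_b}\Big).$$
Then (2) can be rewritten as
$$\chi D+\sum_{e_b=\infty}r_b\;=\;\nu-\sum_{b\in B_0,\ e_b<\infty}\Big(r_b-\frac D{e_b}\Big). \tag{4}$$

**Lemma 2.1.** *Suppose that every finite $e_b$ is at most $T$, where $T\geq30$. Then $\chi\ge1/T$, or $\chi\le-1/42$, or $\chi=0$. If $\chi=0$, there is a flat quotient $(B,\theta)$ with $\operatorname{ord}_b\theta=-k(1-1/e_b)$ for all $b$.*

*Proof.* This is the classification of orbifold curves. If $\chi>0$, then $B=\mathbb P^1$. Either at most two orders differ from 1, and $\chi=1/e+1/e'$, or the nontrivial orders are $(2,2,e)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. In these last cases $\chi$ equals $1/e$, $1/6$, $1/12$ or $1/30$. The bound for negative $\chi$ is Hurwitz's.

If $\chi=0$, then either $g_B=1$ and all orders are 1, or $B=\mathbb P^1$ and the nontrivial orders are one of
$$(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6),\quad(\infty,\infty),\quad(2,2,\infty).$$
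These are the quotients of elliptic curves by $\mu_1,\mu_2,\mu_3,\mu_4,\mu_6$ and of $\mathbb G_m$ by $\mu_1,\mu_2$. ∎

## 3. The basic inequality

Fix $b\in B$. For a real function $u=(u_i)$ on the vertices of $\Gamma_b$, put
$$\bar u=\frac1D\sum_i m_id_iu_i,\qquad \mathcal E(u)=\sum_{\text{edges }ij}m_im_j(u_i-u_j)^2 .$$

**Proposition 3.1.** *For every such $u$,*
$$\sum_i m_id_i\,(u_i-\bar u)^2\;\le\;\Big(K_{\mathcal F}\cdot H+\frac{H^2}{D}\Big)\,\mathcal E(u).$$

*Proof.* We may assume that $\bar u=0$ and that $u$ is not constant. Then $\mathcal E:=\mathcal E(u)>0$, since $\Gamma_b$ is connected. We work on $\tilde X$ and still write $H$ for its pull-back.

*Step 1: a vertical divisor.* Extend $u$ to each pendant chain by the value at the component where the chain is attached. Put $U=\sum m_ju_jC_j$, summed over all components of $\tilde f^*b$. Each component has intersection zero with the whole fibre, which gives Zariski's identity
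$$U^2=-\sum_{i<j}m_im_j(C_i\cdot C_j)(u_i-u_j)^2=-\mathcal E .$$
The pendant chains have degree zero, so $H\cdot U=D\bar u=0$.

*Step 2: base change.* Choose a general $L\in|H|$. It is smooth and irreducible, and avoids the singular points of $\mathcal F$. It meets each $C_i$ transversally in $d_i$ smooth points of the reduced fibre. The map $f|_L:L\to B$ has degree $D$, and its ramification index at a point of $L\cap C_i$ is $m_i$.

The surface $\tilde X\times_BL$ is irreducible, because $\tilde f$ is flat with geometrically irreducible generic fibre. Let $Z$ be the minimal resolution of its normalization. There are projections $q:Z\to\tilde X$, of degree $D$, and $\pi:Z\to L$. The diagonal $x\mapsto(x,x)$ lifts to a section $\sigma\subset Z$ of $\pi$. We claim that
$$\sigma^2=-K_{\mathcal F}\cdot H. \tag{5}$$

Near any point of $L$ the foliation is regular. So there are coordinates $(z,w)$ on $\tilde X$, and a coordinate on $B$, in which $f=w^m$ for some $m\geq1$. Parametrize $L$ by $t\mapsto(z(t),w(t))$. The fibre product is locally $\{w^m=w(t)^m\}$. Its normalization is the disjoint union of the smooth sheets $w=\zeta w(t)$, with $\zeta^m=1$.

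The section lies on the sheet $\zeta=1$. This sheet has coordinates $(z,t)$, in which $\pi=t$ and $q=(z,w(t))$. Thus $\pi$ is a submersion along $\sigma$, and $dq$ maps $\ker d\pi|_\sigma$ isomorphically onto $T_{\mathcal F}|_L$. The normal bundle of $\sigma$ is therefore $T_{\mathcal F}|_L$, which proves (5).

Put $A=\sigma-\frac1Dq^*H$. It has degree zero on the fibres of $\pi$. Since $\sigma\cdot q^*H=H^2$ and $(q^*H)^2=DH^2$,
$$A^2=-K_{\mathcal F}\cdot H-\frac{H^2}D .$$

*Step 3: splitting the pull-back of $U$.* Write $q^*U=\sum_xU_x$, where $x$ runs over the points of $L$ above $b$ and $U_x$ is supported on $\pi^{-1}(x)$. These divisors have pairwise disjoint supports.

Let $x\in L\cap C_i$. Let $\mathbb D$ be a small disc around $b$, and $\mathbb D_x$ the component of its preimage in $L$ that contains $x$. The map $q:\pi^{-1}(\mathbb D_x)\to\tilde f^{-1}(\mathbb D)$ is proper of degree $m_i$. Hence $q_*U_x=m_iU$, and the projection formula gives
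$$U_x^2=U_x\cdot q^*U=-m_i\mathcal E,\qquad U_x\cdot q^*H=0 .$$
Moreover, $U_x\cdot\sigma$ is the local intersection number of $U$ and $L$ at $x$, which is $m_iu_i$. So $A\cdot U_x=m_iu_i$.

*Step 4: the Hodge index theorem.* Put
$$W=A+\sum_i\sum_{x\in L\cap C_i}\frac{u_i}{\mathcal E}\,U_x .$$
This real divisor is orthogonal to the fibre class of $\pi$, which is nonzero and has square zero. The Hodge index theorem gives $W^2\le0$. Since $L\cap C_i$ has $d_i$ points,
$$0\ \ge\ W^2=A^2+\sum_i d_i\Big(\frac{2m_iu_i^2}{\mathcal E}-\frac{m_iu_i^2}{\mathcal E}\Big)=A^2+\frac1{\mathcal E}\sum_im_id_iu_i^2 .$$
This is the asserted inequality. ∎

The inequality is sharp. For $f=x^ay^b/z^{a+b}$ on $\mathbb P^2$ with $a,b$ coprime, and $u=(1,0)$ on the fibre over $0$, both sides equal $ab/(a+b)$.

We shall take for $u$ the indicator function of a set $S$ of components. If $S$ has total weight $w$, the proposition gives
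$$\frac{w(D-w)}D\;\le\;h\sum_{\substack{\text{edges }ij\\ i\in S,\ j\notin S}}m_im_j. \tag{6}$$

## 4. Proof of Theorem B

Assume $D>N$. By (3), $|B_0|\le n$. Put $T=84n\Lambda$. For each $b\in B_0$, choose a component of largest weight in the fibre. Let $e_b$ be its multiplicity if that is at most $T$, and let $e_b=\infty$ otherwise.

If $e_b=\infty$, all multiplicities in the fibre exceed $T/\Lambda=84n$, so $r_b\le D/(84n)$. Hence
$$0\le\sum_{e_b=\infty}r_b\le\frac D{84}. \tag{7}$$

Suppose that $b\in B_0$ and $e=e_b$ is finite. Let $S$ be the set of components of multiplicity $e$. Its weight $w$ is at least $D/n$. At most $n$ edges leave $S$, and each has $m_im_j\le\Lambda e^2$. By (6),
$$D-w\le hn^2\Lambda e^2 .$$
Let $t_b=\sum_{i\notin S}d_i$. All multiplicities in the fibre are at least $e/\Lambda$, so $t_b\le\Lambda(D-w)/e$. Thus both $t_b$ and $(D-w)/e$ lie between $0$ and
$$N_0:=hn^2\Lambda^2T=84\,hn^3\Lambda^3 .$$
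Since $r_b=w/e+t_b$, we get
$$\Big|r_b-\frac De\Big|=\Big|t_b-\frac{D-w}e\Big|\le N_0 .$$

Formula (4) now gives
$$\Big|\chi D+\sum_{e_b=\infty}r_b\Big|\le h+nN_0\le N_1:=85\,hn^4\Lambda^3. \tag{8}$$
We apply Lemma 2.1. If $\chi>0$, then (8) gives $D\le TN_1\le N$. If $\chi<0$, then (7) and (8) give $D/42-D/84\le N_1$, so $D\le 84N_1\le N$. Both contradict $D>N$.

So $\chi=0$. Let $(B,\theta)$ be the flat quotient given by Lemma 2.1. By (1),
$$\operatorname{ord}_{C_i}f^*\theta=k\Big(\frac{m_i}{e_b}-1\Big)\ge-k .$$
This order is nonzero only when $m_i\ne e_b$. By (8), the components with $m_i\neq e_b$ have total degree
$$\sum_{b\in B_0,\ e_b<\infty}t_b+\sum_{e_b=\infty}r_b\le nN_0+N_1\le N .$$
This is case 2. ∎

## 5. The algorithm

We fix an embedding $\overline{\mathbb Q}\subset\mathbb C$. We use the standard effective operations of algebraic geometry in characteristic zero: elimination, factorization, resolution of singularities and computation of linear systems. We also use two known algorithms for a smooth projective curve $C$ over $\overline{\mathbb Q}$.

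**(T)** One can decide whether a divisor on $C$ is torsion in $\operatorname{Pic}(C)$, and compute its order if it is. This is due to Risch [Ri]; see also [BD].

**(E)** One can compute a $\mathbb Z$-basis of the geometric endomorphism ring of $\operatorname{Jac}(C)$, with its action on $H^0(C,\Omega^1_C)$. This is unconditional. It is due to Lombardo [Lo, §3] and Costa–Mascot–Sijsling–Voight [CMSV]; see [SOW, Theorem 7.2.27].

### 5.1 Reduction to a quadrature

Let $V$ be a smooth projective variety over $\overline{\mathbb Q}$ of dimension at least two. Degrees of divisors are taken with respect to a very ample divisor $H$. Let $\omega$ be a rational 1-form defining a codimension one foliation $\mathcal F$.

If $\mathcal F$ has a rational first integral, we write $f:V\dashrightarrow B$ for the map with irreducible general fibre that defines it. This map is defined over $\overline{\mathbb Q}$.

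**Lemma 5.1.** *One can compute an integer $M$ with the following property. If $\mathcal F$ has a rational first integral, then either*

1. *it has one whose polar divisor has degree at most $M$; or*
2. *there is a flat quotient $(B,\theta)$ such that $(f^*\theta)^{\otimes 12/k}=R_0\,\omega^{\otimes12}$, where $R_0\in\mathbb C(V)^*$ has polar divisor of degree at most $M$.*

*Proof.* Suppose first that $V$ is a surface. Blow up until all singularities are elementary, and compute $N$ using the pull-back of $H$. This uses only the foliation, not $f$. Let $g$ be the genus of a smooth hyperplane section.

A general hyperplane section dominates $B$, so $B$ carries a nonconstant function of degree at most $g+1$. In case 1 of Theorem B, this gives a first integral of polar degree at most $(g+1)N$. In case 2, the polar degree of $R_0$ is at most $12N+12\deg(\omega)_0$, where $(\omega)_0$ is the divisor of zeros of $\omega$. Take $M$ at least as large as both numbers.

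In higher dimension, cut $V$ by hyperplanes with algebraically independent coefficients to obtain a smooth surface $X_0$. It is defined over a finitely generated field, which we embed in $\mathbb C$. The number $N$ for $\mathcal F|_{X_0}$ can be computed over the algebraic closure of that field.

By Bertini's theorem, $X_0$ meets every irreducible fibre of $f$ defined over $\overline{\mathbb Q}$ in an irreducible curve. So $f|_{X_0}$ has irreducible general fibre.

Outside a finite set, $X_0$ avoids $\operatorname{Sing}\mathcal F$ and is transverse to $\mathcal F$. Indeed, $\operatorname{Sing}\mathcal F$ has codimension at least two. Passing through a given regular point imposes $\dim V-2$ conditions on the linear section, and tangency to the leaf there imposes two more.

Hence the fibres of $f$ and the polar divisor of $f^*\theta$ restrict to the corresponding divisors for $f|_{X_0}$, with the same degrees. The formula for $M$ from the surface case applies. ∎

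A rational function whose polar divisor $\Delta$ has degree at most $M$ is a quotient of two sections of $\mathcal O_V(MH)$. To see this, take a finite linear projection $p:V\to\mathbb P^{\dim V}$. Then $p^*p_*\Delta\ge\Delta$, and $p^*p_*\Delta\in|(\deg\Delta)H|$.

### 5.2 Deciding the quadrature

**Lemma 5.2.** *Let $\alpha\ne0$ be a closed rational 1-form on a smooth projective variety $Y$ over $\overline{\mathbb Q}$. One can decide whether $\alpha=\varphi^*\xi$ for some rational map $\varphi:Y_{\mathbb C}\dashrightarrow G$, where $G$ is an elliptic curve or $\mathbb G_m$ and $\xi$ is an invariant form.*

*Proof.* Choose a smooth complete intersection curve $C\subset Y$ not contained in the polar locus of $\alpha$. By the Lefschetz theorem, $\pi_1(C)\to\pi_1(Y)$ is surjective. Pull-backs of invariant forms on elliptic curves are holomorphic, while nonzero pull-backs from $\mathbb G_m$ have poles. So there are two cases.

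*The form $\alpha$ is holomorphic.* It is a pull-back from an elliptic curve if and only if its periods form a lattice in $\mathbb C$. The forms $\alpha$ and $\alpha|_C$ have the same periods. Regard $\alpha|_C$ as a form on $J=\operatorname{Jac}(C)$. We must decide whether it comes from an elliptic quotient of $J$.

This holds if and only if some nonzero $\varepsilon\in\operatorname{End}(J)$ satisfies
$$\varepsilon^*H^0(J,\Omega^1_J)\subset\mathbb C\,\alpha|_C .$$
Indeed, given an elliptic quotient $J\to G$, compose it with a nonzero homomorphism $G\to J$. Conversely, the image of such an $\varepsilon$ is an elliptic curve from which $\alpha|_C$ is pulled back.

By (E), the displayed condition is an explicit homogeneous linear system, with algebraic coefficients, in the integer coordinates of $\varepsilon$. Expanding the coefficients in a $\mathbb Q$-basis of a number field reduces it to linear algebra over $\mathbb Q$.

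*The form $\alpha$ has poles.* We must decide whether $\alpha=c\,d\varphi/\varphi$. It is necessary that the poles be simple and that the residue divisor be a nonzero scalar multiple of a nonzero integral divisor $\Delta$. We check this and compute $\Delta$.

If $\varphi$ exists, then $\operatorname{div}\varphi$ is a nonzero rational multiple of $\Delta$. So $\Delta$ has finite order $o$ in $\operatorname{Pic}(Y)$. Writing $o\Delta=\operatorname{div}\varphi_1$, we see that $\alpha$ is a constant multiple of $d\varphi_1/\varphi_1$. The divisor $\Delta|_C$ also has order exactly $o$, because the connected étale cyclic cover defined by $\Delta$ stays connected over $C$.

So we use (T) to test whether $\Delta|_C$ is torsion and to find its order $o$. We then test whether $o\Delta$ is the divisor of a function $\varphi_1$ on $Y$, and whether $\alpha$ is a constant multiple of $d\varphi_1/\varphi_1$. The answer is yes exactly when all these tests succeed. ∎

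### 5.3 Proof of Theorem A

Compute $M$ by Lemma 5.1, and perform the following steps.

**Step 1.** Test whether there are linearly independent $P,Q\in H^0(V,2MH)$ with $d(P/Q)\wedge\omega=0$. If so, answer *yes*.

**Step 2.** Test whether there are nonzero $P,Q\in H^0(V,MH)$ such that $R=P/Q$ satisfies
$$dR\wedge\omega+12R\,d\omega=0. \tag{9}$$
If not, answer *no*. Otherwise compute one such $R$.

**Step 3.** Compute a smooth projective model $Y$ of the field obtained by adjoining a twelfth root $\rho$ of $R$ to $\overline{\mathbb Q}(V)$. By (9), the form $\alpha=\rho\,\omega$ is closed. Return the answer of Lemma 5.2 for $\alpha$.

The tests in Steps 1 and 2 ask whether explicit constructible sets over $\overline{\mathbb Q}$ are nonempty. They are decidable, and their answers are the same over $\overline{\mathbb Q}$ and over $\mathbb C$. So the procedure terminates.

Suppose it answers *yes*. In Step 1 this is clearly correct. In Step 3, a nonconstant function on $G$ pulls back to a first integral that is algebraic over $\mathbb C(V)$. The coefficients of its minimal polynomial are rational first integrals, and they are not all constant.

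Conversely, suppose that $\mathcal F$ has a rational first integral and that Step 1 finds none. Then case 2 of Lemma 5.1 holds. A local $k$-th root of $f^*\theta$ is closed, so $R_0$ satisfies (9), and Step 2 produces some $R$.

By (9), $d(R/R_0)\wedge\omega=0$. Also $R/R_0$ is a quotient of two sections of $\mathcal O_V(2MH)$. Since Step 1 failed, $R/R_0$ is constant.

Write $\theta=a\,\tau^{\otimes k}$, where $\tau$ is a rational 1-form on $B$ and $a\in\mathbb C(B)$. Then $(\alpha/f^*\tau)^k$ is a constant multiple of $f^*a$. The group $\mu_k$ acts faithfully on $\mathbb C\xi$, so $\mathbb C(G)$ is generated over $\mathbb C(B)$ by $\xi/\tau$, with minimal polynomial $t^k-a$.

There is therefore an embedding $\mathbb C(G)\to\mathbb C(Y)$ over $\mathbb C(B)$ that sends $\xi/\tau$ to a constant multiple of $\alpha/f^*\tau$. Thus $\alpha$ is the pull-back of an invariant form on $G$, and Step 3 answers *yes*.

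When the answer is *yes*, we find a first integral by repeating Step 1 with increasing multiples of $H$. ∎

### 5.4 Proof of Corollary D

Apply Theorem A. If there is a rational first integral, both questions have answer yes. Assume that there is none.

By Singer's theorem [Si], a Liouvillian first integral exists if and only if $\mathcal F$ is *transversely affine*. This means that $d\omega=\omega\wedge\eta$ for some closed rational 1-form $\eta$. For plane foliations without a rational first integral, Cousin, Lins Neto and Pereira give an algorithm that decides whether such an $\eta$ exists and computes one [CLP, §1.2 and §6]. This settles the first question.

An integrating factor $R^{1/k}$ gives such a form, namely $\eta_1=dR/(kR)$. So for the second question we may assume that some $\eta$ has been found. If $\eta$ has simple poles and rational residues, it has this shape and the answer is yes. Otherwise, we claim that the answer is yes exactly when
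$$du+u\eta=\omega \tag{10}$$
has a rational solution $u$.

If it does, then $\omega/u=du/u+\eta$ is closed. Conversely, suppose that $\eta_1$ exists. Then $\eta-\eta_1$ is a nonzero closed form proportional to $\omega$, so it equals $\omega/u$ for a rational function $u$. Both $R^{1/k}$ and $1/u$ are integrating factors, so $d(Ru^k)\wedge\omega=0$ and $Ru^k$ is constant. Thus $\eta_1=-du/u$, which gives (10).

The system $du=c\,\omega-u\eta$, $dc=0$ is an integrable linear connection. Its rational solutions can be computed [BCEW], and this decides (10). ∎

## 6. Uniform results in the plane

Let $\mathcal F$ be a foliation of degree $d$ on $\mathbb P^2_{\mathbb C}$ with a rational first integral. Its Milnor numbers add up to $\mu=d^2+d+1$. Let $X\to\mathbb P^2$ be obtained by blowing up non-elementary singular points until none remains, and let $\ell$ be the number of blow-ups.

A singular point of Milnor number $\mu_p$ is resolved into elementary ones by at most $2\mu_p+1$ blow-ups, and each blow-up raises the total Milnor number by at most one [IY, §8]. Hence
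$$\ell\le3\mu,\qquad s\le4\mu. \tag{11}$$
Let $H$ be the pull-back of a line, so that $h=\nu=d+2$.

The number $\Lambda$ is not bounded in terms of $d$. For Theorem C we use the following substitute.

**Lemma 6.1.** *In any fibre, let $m^*$ be the largest multiplicity of a component of positive degree. Then every component of that fibre has multiplicity at most $4^\ell n\,m^*$.*

*Proof.* The curves of degree zero on $X$ are the exceptional curves $E_1,\dots,E_\ell$. Let $w_j\ge0$ be the multiplicity of $E_j$ in the fibre, and put $W=\sum w_jE_j$. We claim that
$$-W\cdot E_j\le s\,m^*\quad\text{for all }j. \tag{12}$$

This is clear if $w_j=0$. Otherwise $E_j$ is a smooth invariant curve, and $E_j^2$ is the sum of its Camacho–Sad indices [Br, Ch. 3]. The index at a node is positive. The index at a saddle is $-m'/w_j$, where $m'$ is the multiplicity of the other branch. So
$$w_jE_j^2+\sum_{\text{saddles on }E_j}m'\ge0 .$$
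The saddles whose other branch is exceptional are already counted in $W\cdot E_j$. The others contribute at most $s\,m^*$. This proves (12).

The matrix $-(E_i\cdot E_j)$ equals $PP^t$, where the proximity matrix $P$ is unitriangular with off-diagonal entries in $\{0,-1\}$. The entries of $P^{-1}$ are nonnegative, and its row and column sums are at most $2^\ell$. Multiplying (12) by $(PP^t)^{-1}$ gives $w_j\le4^\ell s\,m^*$. ∎

### Proof of Theorem C

Let $\delta$ be the least degree of an invariant curve in $\mathbb P^2$. Then $D\ge\delta$, and every $d_i$ is either $0$ or at least $\delta$. Put $T=168n$, and suppose that
$$\delta>h\,4^\ell n^3T^3. \tag{13}$$
By (3), $|B_0|\le n$. We define $e_b$ for each $b\in B_0$.

Suppose first that the components of multiplicity at most $T$ have total weight at most $D/T$. Then $r_b\le2D/T=D/(84n)$, and we put $e_b=\infty$.

Otherwise, some component has multiplicity $e\le T$ and weight at least $D/(nT)$. We put $e_b=e$, and let $S$ be the set of components of multiplicity $e$. We claim that $S$ contains every component of positive degree.

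If not, let $m'$ be the largest multiplicity of a component of positive degree outside $S$. Then $m^*\le em'$, and the weight $w$ of $S$ satisfies $D-w\ge m'\delta$. By (6) and Lemma 6.1,
$$\frac{m'\delta}{nT}\le\frac{w(D-w)}{D}\le h\cdot n\cdot e\cdot4^\ell n\,em' .$$
This contradicts (13). The claim follows, and so $r_b=D/e_b$.

Formula (4) now reads
$$\chi D+\sum_{e_b=\infty}r_b=d+2,$$
and the sum lies between $0$ and $D/84$. Apply Lemma 2.1.

- If $\chi<0$, the left side is negative, which is impossible.
- If $\chi>0$, then $\delta\le D\le T(d+2)$.
- If $\chi=0$, the reduced fibres with $e_b=\infty$ have total degree $d+2$, so $\delta\le d+2$.

Thus (13) is false. By (11), the theorem holds with
$$C_d=168^3\,(d+2)\,4^{3\mu}\,(4\mu+4)^6,\qquad \mu=d^2+d+1. \qquad ∎$$

### Proof of Corollary E

By (11), $\Lambda\le\lambda^{4\mu}$, where we may assume $\lambda\geq 1$. So $N$ is at most a constant $N'$ depending only on $d$ and $\lambda$.

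In a fixed affine chart, define each foliation by a polynomial form $\omega$ of degree at most $d+1$ with isolated zeros. Theorem B gives a closed form $R^{1/k}\omega$, namely $df$ or $(f^*\theta)^{1/k}$. In both cases the zeros and poles of $R$ lie on a curve of degree at most $3N'$.

The closed form $\eta=dR/(kR)$ satisfies $d\omega=\omega\wedge\eta$. It can be written as $\eta_0/Q$, with $\eta_0$ and $Q$ polynomial of degree at most $3N'$. Hence there are a nonzero polynomial $Q$ and a nonzero polynomial form $\eta_0$, of degree at most $3N'$, such that:

- $Q\,d\eta_0=dQ\wedge\eta_0$;
- $Q\,d\omega$ and $\omega\wedge\eta_0$ are linearly dependent over $\mathbb C$.

If $\eta=0$, take $Q=1$ and $\eta_0=dx$.

These conditions define a closed set of triples $([\omega],[Q],[\eta_0])$ in a product of projective spaces. Its projection to the first factor is closed, so it contains the Zariski closure in question.

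Consider any such triple. If $\omega\wedge\eta_0\neq0$, then $d\omega=\omega\wedge(c\,\eta_0/Q)$ for a constant $c$. If $\omega\wedge\eta_0=0$, the foliation is defined by the closed rational form $\eta_0/Q$. In both cases it is transversely affine. ∎
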